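\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,lmodern,amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Hg}{\mathcal{H}_g}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Wt}{\widetilde{W}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\newcommand{\defterm}{\textbf}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
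\numberwithin{equation}{section}

\title[Galois orbits in isogeny classes]{Equidistribution of Galois orbits in isogeny classes of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $s$ be an algebraic point of the moduli space of principally polarised abelian varieties.
The Andr\'e--Pink--Zannier conjecture, now a theorem, describes the Zariski closures of subsets of the isogeny class of~$s$.
One expects more, namely that Galois orbits in the isogeny class are equidistributed.
We prove this, with a power saving, for all points whose minimal isogeny from $s$ has enough small prime factors in its degree and which avoid weakly special subvarieties of small degree.
The Mumford--Tate conjecture is not assumed, and the primes are not confined to a finite set.
The proof combines the Masser--W\"ustholz isogeny theorem with an auxiliary modular form on a congruence cover.
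\end{abstract}

\maketitle

\section{Introduction}

Write $\Ag$ for the moduli space of principally polarised abelian varieties of dimension~$g$, and $\mu$ for the probability measure on $\Ag(\C)$ coming from the invariant volume of the Siegel upper half space.
Fix a number field $K\subset\C$.
For $t\in\Ag(\Qbar)$, let $\mu_t$ be the uniform probability measure on the orbit $\Gal(\Qbar/K)\cdot t$.
This paper is about the following conjecture.

\begin{conjecture}\label{conj}
Let $s\in\Ag(K)$ and let $(t_j)$ be a sequence in the isogeny class of~$s$.
Suppose that each proper weakly special subvariety of $\Ag$ meets the Galois orbit of $t_j$ for only finitely many~$j$.
Then $\mu_{t_j}$ converges to~$\mu$.
\end{conjecture}

Isogenies are not required to respect polarisations.
As in~\cite{Orr}, the \defterm{complexity} of a point $t$ in the isogeny class is the least degree $N$ of an isogeny $A_s\to A_t$.
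We write $N_P$ for the largest divisor of $N$ whose prime factors are all at most~$P$.
We write $D(t)$ for the least degree, in a fixed projective embedding of the Satake compactification, of a proper weakly special subvariety of positive dimension which meets the Galois orbit of~$t$.
If there is no such subvariety then $D(t)=\infty$.
For a function $f$ on $\Ag(\C)$, let $\|f\|$ be the sum of $\sup|f|$ and the Lipschitz constant of $f$ for the invariant metric.

\begin{theorem}\label{main}
There is $\delta>0$, depending only on $g$, with the following property.
For every $s\in\Ag(K)$ there is a constant $c$ such that, for every point $t$ of complexity $N$ in the isogeny class of $s$, every $P\geq2$ and every bounded Lipschitz function~$f$,
\[ \left|\int f\,d\mu_t-\int f\,d\mu\right|\leq c\,\|f\|\,\frac{P+\log N}{\min(N_P,D(t))^{\delta}}. \]
\end{theorem}

Suppose that $s$ is \defterm{Hodge generic}, that is, its Mumford--Tate group is $\GSp_{2g}$.
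Then $D(t)=\infty$ throughout the isogeny class.
Moreover a minimal isogeny $A_s\to A_t$ pulls back the polarisation of $A_t$ to $m(t)$ times that of $A_s$, for an integer $m(t)$ with $m(t)^g=N$.

\begin{theorem}\label{generic}
Let $s\in\Ag(K)$ be Hodge generic, and let $t$ vary in its isogeny class.
\begin{enumerate}[(i)]
\item If $N$ has no prime factor greater than $N^{\delta/2}$, then
$\int f\,d\mu_t=\int f\,d\mu+O(\|f\|N^{-\delta/2})$.
In particular every infinite Galois stable set of such points is dense in $\Ag(\C)$ for the complex topology.
\item There is a set of integers of density one, depending only on $g$, such that $\mu_t\to\mu$ as $m(t)$ tends to infinity in this set.
\end{enumerate}
\end{theorem}

Equidistribution was the first method applied to subvarieties containing many isogenous points.
When $s$ is Galois generic, Galois orbits fill out Hecke correspondences up to bounded index, and Pink~\cite{Pink} was able to apply the theorem of Clozel, Oh and Ullmo~\cite{COU}.
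Orr~\cite{Orr} removed the hypothesis on Galois images, for curves, by using the isogeny theorem and the Pila--Zannier method.
Richard and Yafaev~\cite{RY25} then proved the Andr\'e--Pink--Zannier conjecture for all Shimura varieties of abelian type.
These last two results concern Zariski closures, as does the Zilber--Pink conjecture.
They leave open the possibility that all the Galois orbits in question avoid some open subset of $\Ag(\C)$.

The closest earlier result on Conjecture~\ref{conj} is another theorem of Richard and Yafaev~\cite{RY17}, based on work of Richard and Zamojski~\cite{RZ} and on Ratner's theorems.
For polarised isogenies whose degrees involve a fixed finite set of primes, they show that every limit of the measures $\mu_t$ is a finite combination of homogeneous measures on certain real submanifolds.
To show that these submanifolds are algebraic subvarieties they assume the Mumford--Tate conjecture, and they obtain no rate of convergence.
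Theorem~\ref{main} allows the primes to grow, gives a polynomial rate, and identifies the limit unconditionally.
Polynomial rates are known for closed orbits of semisimple groups in compact adelic quotients~\cite{ELMW}.
Without the Mumford--Tate conjecture, however, a Galois orbit is not known to come from a closed orbit of any group.

We do not prove Conjecture~\ref{conj} in full.
Theorem~\ref{main} says nothing when $N$ has too few small prime factors, for instance when $m(t)$ is prime.
It also says nothing when $D(t)$ is less than $(\log N)^{1/\delta}$, and for this reason it does not contain the theorem of~\cite{RY17}.

\medskip

The starting point of the proof is that $t$ has height $O(\log N)$.
This is too large for the equidistribution theorems for small points, such as~\cite{SUZ}, but it is very small compared with the size of the Galois orbit.
We find many conjugates of $t$ which are related to $t$ by isogenies of moderate degree.
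Together they define a point on a congruence cover of~$\Ag$.
If $\mu_t$ is far from $\mu$, then the spectral gap for Hecke operators forces many conjugates of this point into a polynomially small part of the cover.
There is a modular form which is so small on that part that the product formula makes it vanish at the point.
Hence $t$ lies on a subvariety of small degree, and a zero estimate turns this into a weakly special subvariety.
The zero estimate, Proposition~\ref{zero}, is a form of the Andr\'e--Pink--Zannier statement which is polynomial in the degree of the subvariety and independent of its height.

Several of the ideas have precedents.
Linnik's ergodic method also sets a spectral gap against an arithmetic bound on concentration (see~\cite{EMV}).
Intersecting a subvariety with its Hecke translates is the method of Edixhoven and Yafaev~\cite{EY}.
Our study of stabilisers follows Ullmo~\cite{Ull} and Richard and Ullmo~\cite{RU}.
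Comparisons between $p$-adic orbits and denominators, like Lemma~\ref{padic}, appear in~\cite{RY24}.

Section~\ref{sec:background} collects known results.
Section~\ref{sec:main} contains the construction of the auxiliary form and the deduction of the theorems.
The zero estimate is proved in section~\ref{sec:zero}, and the nearby conjugates are found in section~\ref{sec:clusters}.

\section{The moduli space and its Hecke correspondences}\label{sec:background}

The material in this section is standard.
Throughout the paper $\kappa$ and $\delta$ denote positive constants depending only on~$g$, and $c$ denotes a positive constant which may also depend on $s$ and~$K$.
Unless they carry a subscript, their values can change from one occurrence to the next.
In this section $c$ depends only on $g$, except in Theorem~\ref{isogeny}.

\subsection{Degrees and volumes}

Put $G=\Sp_{2g}$, $\Gamma=G(\Z)$ and $n=\dim\Ag$.
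We regard a point $\tau$ of the Siegel space $\Hg$ as a complex structure on $\R^{2g}$ for which the standard symplectic form is a Riemann form.
Thus $\tau$ gives $\R^{2g}$ a Euclidean norm in which $\Z^{2g}$ has covolume~$1$.
Let $\rho(\tau)$ be the least norm of a non-zero vector of~$\Z^{2g}$.
It depends only on the image of $\tau$ under $\pi\colon\Hg\to\Ag(\C)$.
We write $d$ for the invariant distance on $\Hg$ and $B(\tau,r)$ for its balls.

Fix non-zero modular forms $\theta_0,\dotsc,\theta_e$ for $\Gamma$, of a common weight $k$, which give an embedding $\theta$ over $\Q$ of the Satake compactification.
Number them so that $\theta_1/\theta_0,\dotsc,\theta_n/\theta_0$ are algebraically independent.
Subvarieties are closed but need not be irreducible.
The \defterm{degree} of a subvariety is the sum of the degrees of its geometric irreducible components, so that B\'ezout's theorem reads $\deg(W\cap W')\leq\deg W\deg W'$.

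The degree of an irreducible subvariety of an arithmetic quotient, with respect to an automorphic line bundle on the Baily--Borel compactification, is the integral of the top power of the invariant Chern form (\cite{Mum}, \cite[Theorem~5.20]{Kol}).
In particular, the degree of an irreducible subvariety of $\Ag$ is its Riemannian volume multiplied by a factor depending only on $g$ and its dimension.

Fix a holomorphic chart, centred at some point $\tau_*$, which maps a neighbourhood of the closed unit polydisc of $\C^n$ into $B(\tau_*,1)$.
Translating by $G(\R)$ gives such a chart at every point, which we call a \defterm{standard chart}.
Vectors in $\C^{e+1}$ are given the maximum norm.

\begin{lemma}\label{local}
There is $r_0\in(0,1)$ such that the following hold for every $\tau\in\Hg$.
\begin{enumerate}[(i)]
\item In a standard chart at $\tau$, the ball $B(\tau,r_0)$ lies in the polydisc of radius~$1/2$.
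\item The map $\theta\circ\pi$ has a holomorphic lift $\Theta\colon B(\tau,1)\to\C^{e+1}$ such that $|\Theta|\leq c$ everywhere and $|\Theta|\geq1$ on $B(\tau,r_0)$.
\item At most $c\rho(\tau)^{-8g^3}$ elements $\gamma\in\Gamma$ satisfy $d(\gamma\tau,\tau)\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds for all small~$r_0$.
For (ii) we may assume that $\tau$ is in the Siegel fundamental domain.
Then imaginary parts are uniformly bounded below on $B(\tau,1)$, so the $\theta_l$ are uniformly bounded there.
They have no common zero on the Satake compactification, so $\max_l|\theta_l(\tau)|$ is uniformly bounded away from zero.
By Cauchy's estimates in a standard chart the same is true on $B(\tau,r_0)$, if $r_0$ is small.
Take $\Theta$ to be a constant multiple of $(\theta_0,\dotsc,\theta_e)$.

In (iii), $\gamma$ has bounded operator norm for the Euclidean structure given by~$\tau$.
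By Minkowski's second theorem, $\Z^{2g}$ contains $2g$ independent vectors of norm at most $c\rho^{1-2g}$.
Their images determine $\gamma$, and there are at most $c\rho^{-4g^2}$ possibilities for each image.
\end{proof}

\subsection{Hecke correspondences}\label{subsec:hecke}

Let $B$ be a principally polarised complex abelian variety and $\Lambda=H_1(B,\Z)$.
A \defterm{$q$-neighbour} of $\Lambda$ is a lattice $\Lambda'$, self-dual for the symplectic form, such that $q\Lambda\subset\Lambda'\subset q^{-1}\Lambda$.
It defines the principally polarised abelian variety $H_1(B,\R)/\Lambda'$.
The map $\Lambda'\mapsto E=q^{-1}\Lambda'/\Lambda$ identifies $q$-neighbours with maximal isotropic subgroups of $B[q^2]$, and the abelian variety just defined is $B/E$.
Hence there are at most $q^{8g^2}$ $q$-neighbours.

Let $\Ag(m)$ be the moduli space over $\Q$ with full level $m=3q^2$ structure.
It is irreducible over $\Q$, and it is a Galois cover of $\Ag$ with group $\GSp_{2g}(\Z/m)/\{\pm1\}$.
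Denote the covering map by~$\pi_0$.
Each maximal isotropic subgroup $E$ of $(\Z/q^2)^{2g}$ gives a finite morphism $\pi_E\colon\Ag(m)\to\Ag$ over $\Q$, sending $B$ to~$B/E$.
On a connected component of $\Ag(m)(\C)$ it has the form $\tau\mapsto\pi(\gamma\tau)$, where $\gamma\in G(\Q)$ and $\gamma^{-1}\Z^{2g}$ is the corresponding neighbour.
For a subvariety $W$ put $T_q(W)=\bigcup_E\pi_E(\pi_0^{-1}W)$.
Let $\Sigma_q\subset\Ag$ be the set of those $B$ which are isomorphic to the polarised variety defined by some $q$-neighbour $\Lambda'\neq\Lambda$.

\begin{lemma}\label{hecke-degree}
If $W$ is equidimensional, then $T_q(W)$ is equidimensional of the same dimension and $\deg T_q(W)\leq q^{8g^2}\deg W$.
The set $\Sigma_q$ is a finite union of proper special subvarieties, and $\deg\Sigma_q\leq cq^{8g^2}$.
\end{lemma}

\begin{proof}
The correspondence $T_q$ has at most $q^{8g^2}$ branches and each is a local isometry, so the first assertion follows by comparing volumes.
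For the same reason its graph has degree at most $2^nq^{8g^2}\deg\Ag$ in the Segre embedding.
We obtain $\Sigma_q$ by discarding the trivial branch and intersecting with the diagonal, so B\'ezout's theorem bounds its degree.
Finally $\Sigma_q$ is the union of the images of the fixed loci of certain elements of $G(\Q)\setminus\Gamma$.
These images are proper special subvarieties of PEL type.
\end{proof}

For $\gamma\in G(\Q)$, let $T_\gamma$ be the averaging operator on $L^2(\Ag(\C),\mu)$ attached to the double coset $\Gamma\gamma\Gamma$.
Let $q(\gamma)$ be the least common denominator of the entries of~$\gamma$.

\begin{theorem}[{\cite[Theorem~1.1]{COU}}]\label{gap}
The norm of $T_\gamma$ on functions of integral zero is at most $cq(\gamma)^{-\delta}$.
\end{theorem}

\subsection{Weakly special subvarieties}\label{subsec:monodromy}

An irreducible subvariety of $\Ag$ is \defterm{weakly special} if it is totally geodesic.
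The equivalent description by Shimura data is given in \cite[Theorem~4.3]{Moo}.
We use the following consequences of the theorem of the fixed part (\cite{And}, \cite[section~3]{Moo}).

Let $W\subset\Ag$ be irreducible of positive dimension.
The group $\Gamma$ permutes the irreducible analytic components of $\pi^{-1}(W)$ transitively.
Let $\Wt$ be one of them, let $\Gamma_W$ be its stabiliser in $\Gamma$, and let $H$ be the identity component of the Zariski closure of~$\Gamma_W$.
Then $H$ is a semisimple $\Q$-group, none of whose $\Q$-simple factors is compact over~$\R$.
The set $\Wt$ lies in a single orbit $X$ of $H(\R)^+$, and $X$ is a totally geodesic complex submanifold.
For every $\Q$-simple factor $H_1$ of $H$ and every $x\in X$, the set $\pi(H_1(\R)^+x)$ is a weakly special subvariety of positive dimension.

\subsection{Heights and isogenies}

For $t\in\Ag(\Qbar)$, let $h(t)$ be $2$ plus the absolute logarithmic Weil height of~$\theta(t)$.
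By Faltings~\cite{Fal}, the ratio of $h(t)$ to $\max(1,h_F(A_t))$ is bounded above and below, where $h_F$ is the stable Faltings height.
Furthermore an isogeny of degree $N$ increases $h_F$ by at most $\frac12\log N$.
The matrix lemma of Masser~\cite{Mas}, in the form given in~\cite{Aut}, says that
\begin{equation}\label{matrix}
\frac1{[\Q(t):\Q]}\sum_{t'}\rho(t')^{-2}\leq c\,h(t),
\end{equation}
where $t'$ runs over the conjugates of $t$ over~$\Q$.

\begin{theorem}[\cite{MW}, \cite{GR}]\label{isogeny}
Let $A$ be an abelian variety of dimension $g$ over~$K$.
If $B$ is defined over a finite extension $K'$ of $K$ and is isogenous to $A$ over $\Qbar$, then there is an isogeny $A\to B$ over $\Qbar$ of degree at most $c(A,K)[K':K]^\kappa$.
\end{theorem}

\begin{theorem}[\cite{Ser}]\label{independence}
Let $A$ be an abelian variety over~$K$.
After a finite extension of $K$, the image of $\Gal(\Qbar/K)$ in $\prod_p\GL(T_pA)$ is the product of its images in the factors.
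\end{theorem}

\section{Proof of main theorem}\label{sec:main}

\subsection{Clusters}

Let $t\in\Ag(\Qbar)$.
A \defterm{cluster} at $t$, of \defterm{size} $R$ and \defterm{level} $Q$, is a set of $R$ distinct $Q$-neighbours of $H_1(A_t,\Z)$, each of which defines a conjugate of $t$ over~$K$.
The lattices are required to be distinct, but the conjugates are not.
We always take $Q\geq2$.

In proving Theorem~\ref{main} we may replace $K$ by a finite extension~$K'$.
Indeed $\mu_t$ is an average of the measures attached over $K'$ to the conjugates of~$t$.
These conjugates have complexity $N$, and their invariants $D$ over $K'$ are at least~$D(t)$.
So from now on we assume that $s$ comes from a principally polarised abelian variety $A$ over $K$, that all endomorphisms of $A$ are defined over $K$, and that the conclusion of Theorem~\ref{independence} holds over~$K$.

\subsection{Outline of proof}

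The main step is the following criterion, which applies to any algebraic point.
Its constants $c$ depend only on $g$ and $[K:\Q]$.

\begin{proposition}\label{criterion}
Let $t\in\Ag(\Qbar)$ have a cluster of size $R$ and level~$Q$.
Then at least one of the following holds.
\begin{enumerate}[(a)]
\item The point $t$ lies on a proper subvariety of $\Ag$, defined over $\Q$, of degree at most $cQ^\kappa$.
\item For every bounded Lipschitz function $f$,
\[ \left|\int f\,d\mu_t-\int f\,d\mu\right|\leq c\,\|f\|\,h(t)(\log Q)\,R^{-\delta}. \]
\end{enumerate}
\end{proposition}

In order to apply it we have to exclude (a) and to find clusters.
This is done by the next two propositions, which are proved in sections \ref{sec:zero} and~\ref{sec:clusters}.
In both of them $t$ is a point of complexity $N$ in the isogeny class of $s$, and $P\geq2$.

\begin{proposition}\label{zero}
If $t$ lies on a proper subvariety of $\Ag$, defined over $K$, of degree at most $T$, then $\min(N_P,D(t))\leq c(PT)^\kappa$.
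\end{proposition}

\begin{proposition}\label{clusters}
There are constants $c_1$ and $\kappa_1$ such that, if $R\geq2$ and $N_P\geq c_1(PR)^{\kappa_1}$, then $t$ has a cluster of size at least $R$ and level at most $c_1(PR)^{\kappa_1}$.
\end{proposition}

\subsection{Proof of Proposition~\ref{criterion}}

Write $h=h(t)$.
Let $f$ be real valued with $\int f\,d\mu=0$ and $\|f\|\leq1$, and suppose that
\[ \epsilon=\int f\,d\mu_t>0. \]
It is enough to show that either (a) holds or $\epsilon\leq ch(\log Q)R^{-\delta}$.

We begin by attaching a cover of $\Ag$ to the cluster.
Choose a level $m=3Q^2$ structure on~$A_t$.
The cluster becomes a list $E_1,\dotsc,E_R$ of distinct maximal isotropic subgroups of $(\Z/Q^2)^{2g}$.
Let $\cG=\GSp_{2g}(\Z/m)$, let $\cG_0$ be the subgroup which preserves every $E_i$, and put
\[ Y=\Ag(m)/\cG_0,\qquad \Delta=[\cG:\cG_0]\leq m^{4g^2}. \]
The variety $Y$ is irreducible over~$\Q$.
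It carries morphisms $\pi_0$ and $\pi_i=\pi_{E_i}$ to $\Ag$, defined over $\Q$, and $\pi_0$ has degree~$\Delta$.
The level structure gives a point $y\in Y(\Qbar)$ such that $\pi_0(y)=t$ and every $\pi_i(y)$ is a conjugate of $t$ over~$K$.

The space $Y(\C)$ is a disjoint union of quotients of $\Hg$ by subgroups of $\Gamma$, whose indices add up to~$\Delta$.
Give it the quotient metric, with distinct components at infinite distance.
Let $\nu$ be the measure on $Y(\C)$ which is locally the pull-back of $\mu$; its total mass is~$\Delta$.

\begin{lemma}\label{concentration}
There are a set $\cB$, containing a proportion at least $\epsilon/4$ of the conjugates of $y$ over $K$, and points $y_1,\dotsc,y_J\in Y(\C)$, such that every point of $\cB$ is at distance less than $r_0$ from some $y_j$ and
\[ J\leq c\,\Delta\,R^{-\delta}(h/\epsilon)^\kappa. \]
\end{lemma}

\begin{proof}
Consider the function $\Phi=R^{-1}\sum_{i=1}^R f\circ\pi_i$ on $Y(\C)$.
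It is bounded by $1$ and is $1$-Lipschitz.

Fix a connected component of $Y(\C)$ and write $\pi_i(\tau)=\pi(\gamma_i\tau)$ on it.
The mean of $(f\circ\pi_i)(f\circ\pi_{i'})$ over this component is $\langle T_\gamma f,f\rangle$, where $\gamma=\gamma_i\gamma_{i'}^{-1}$.
The lattices $\gamma_i^{-1}\Z^{2g}$ are distinct, and the $i$-th is a $q(\gamma)$-neighbour of the $i'$-th.
So for each $i'$ and each $x\geq1$, at most $x^{8g^2+1}$ values of $i$ give $q(\gamma)\leq x$.
By Theorem~\ref{gap}, the mean of $\Phi^2$ is at most $x^{8g^2+1}/R+cx^{-\delta}$.
Taking $x$ to be a small power of $R$ and summing over the components, we get
\begin{equation}\label{variance}
\int\Phi^2\,d\nu\leq c\Delta R^{-\delta}.
\end{equation}

Each $\pi_i$ sends the uniform measure on the conjugates of $y$ to~$\mu_t$.
Hence the mean of $\Phi$ over these conjugates is $\epsilon$, and $\Phi\geq\epsilon/2$ at a proportion at least $\epsilon/2$ of them.
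By~\eqref{matrix}, all but a proportion $\epsilon/4$ of the conjugates $y'$ satisfy $\rho(\pi_0y')^{-2}\leq ch/\epsilon$.
Let $\cB$ be the set of conjugates with both properties.

Put $\eta=r_0\epsilon/4$, and let $\{y_1,\dotsc,y_J\}$ be a maximal subset of $\cB$ whose points are at mutual distance at least~$2\eta$.
Every point of $\cB$ is within $2\eta<r_0$ of some~$y_j$.
The open balls of radius $\eta$ around the $y_j$ are disjoint, and $\Phi\geq\epsilon/4$ on them.
By Lemma~\ref{local}(iii), each has measure at least $c^{-1}\eta^{2n}(\epsilon/h)^{4g^3}$.
Comparison with~\eqref{variance} bounds~$J$.
\end{proof}

The next lemma says that a point of small height cannot be concentrated in this way unless it lies on a small subvariety.

\begin{lemma}\label{auxiliary}
There is a constant $c_2$ such that (a) holds whenever
\[ c_2\,J\,\bigl(h(\log Q)/\epsilon\bigr)^{n+1}\leq\Delta. \]
\end{lemma}

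\begin{proof}
\emph{A space of functions on $Y$.}
Imposing the conditions that define $\cG_0$ one at a time, and omitting those which are redundant, we find at most $\log_2\Delta$ of the $E_i$ whose common stabiliser is~$\cG_0$.
Let $I$ consist of their indices together with $0$, and put $r=|I|\leq c\log Q$.
If $\End B=\Z$, then distinct subgroups of $B$ of the same order have non-isomorphic quotients.
So an element of $\cG$ which fixes the morphism $\pi_i$ preserves~$E_i$.
By Galois theory, the field $\Q(Y)$ is generated by the functions
\[ w_{il}=(\theta_l/\theta_0)\circ\pi_i\qquad(i\in I,\ 1\leq l\leq e). \]

Put $u=(w_{01},\dotsc,w_{0n})$ and $L=[\Q(Y):\Q(u)]$, so that $\Delta\leq L\leq c\Delta$.
There is a primitive element $\xi=\sum n_{il}w_{il}$ of this extension with integers $0\leq n_{il}\leq L^2$, because the discriminant of $\xi$ is a non-zero polynomial of degree less than $L^2$ in the~$n_{il}$.
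The functions
\[ u^\alpha\xi^\beta\qquad(|\alpha|\leq L,\ 0\leq\beta<L) \]
are linearly independent over~$\Q$.
Their number $n_0$ satisfies $\Delta L^n/n!\leq n_0\leq\exp(cL)$.

After multiplication by $\prod_{i\in I}(\theta_0\circ\pi_i)^{2L}$, the function $u^\alpha\xi^\beta$ becomes a polynomial $F_{\alpha\beta}$ with integer coefficients in the $r$ blocks of variables $\theta\circ\pi_i$, homogeneous of degree $2L$ in each block.
We consider combinations $F=\sum b_{\alpha\beta}F_{\alpha\beta}$ with integers $|b_{\alpha\beta}|\leq\exp(L)$.
The sum of the absolute values of the coefficients of such an $F$ is at most $\exp(cL\log Q)$.
For a point $y'$ of $Y$ over a valued field, put
\[ \|F\|(y')=\frac{|F((\theta(\pi_iy'))_{i\in I})|}{\prod_{i\in I}|\theta(\pi_iy')|^{2L}}. \]
This is at most $\exp(cL\log Q)$ in the archimedean case and at most $1$ otherwise.

\smallskip
\emph{Choice of $F$.}
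Let $a=\lceil c_3h(\log Q)/\epsilon\rceil$, where $c_3$ is a sufficiently large constant.
For each $j$, lift $y_j$ to $\tau_j\in\Hg$.
Near $\tau_j$ each $\pi_i$ is the composite of an isometry with~$\pi$.
So Lemma~\ref{local}(ii) gives lifts of the maps $\theta\circ\pi_i$ which have norm at most $c$ on $B(\tau_j,1)$ and at least $1$ on $B(\tau_j,r_0)$.
Substitute them into $F$ and use a standard chart at~$\tau_j$.
We obtain a holomorphic function $F_j$ on the closed unit polydisc, depending linearly on $(b_{\alpha\beta})$, with
\[ |F_j|\leq\exp(cL\log Q)\leq\exp(aL). \]
Its Taylor coefficients satisfy the same bound.

Consider the Taylor coefficients of $F_1,\dotsc,F_J$ of total degree less than~$8aL$.
There are at most $J(8aL)^n$ of them.
The disc of radius $\exp(aL)$ can be covered by at most $\exp(7aL)$ sets of diameter $\exp(-2aL)$.
On the other hand there are at least $\exp(Ln_0)$ integer vectors with $0\leq b_{\alpha\beta}\leq\exp(L)$.
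If $c_2$ is large enough in terms of $c_3$, the hypothesis of the lemma gives
\[ 7aL\cdot J(8aL)^n<\Delta L^{n+1}/n!\leq Ln_0. \]
By the box principle there is a non-zero vector $(b_{\alpha\beta})$, with $|b_{\alpha\beta}|\leq\exp(L)$, for which all these coefficients have absolute value at most $\exp(-2aL)$.
For this choice, on the polydisc of radius $1/2$ we have
\[ |F_j|\leq2^n\exp(-2aL)+c\exp(aL)\,2^{-4aL}\leq\exp(-aL). \]
By Lemma~\ref{local}(i), it follows that $\|F\|\leq\exp(-aL)$ at every point of~$\cB$.

\smallskip
\emph{The product formula.}
Suppose that $F$ does not vanish at~$y$.
Then the normalised sum of $\log\|F\|(y)$ over the places of $\Q(y)$ is $-2L$ times the sum of the Weil heights of the points $\pi_i(y)$, $i\in I$.
These points are conjugates of $t$, so the normalised sum is at least $-2Lrh$.
A proportion at least $\epsilon/(4[K:\Q])$ of the complex embeddings of $\Q(y)$ send $y$ into~$\cB$.
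Therefore
\[ -2Lrh\leq cL\log Q-\frac{\epsilon aL}{4[K:\Q]}. \]
Since $r\leq c\log Q$, this is false when $c_3$ is large.
So $F$ vanishes at~$y$.

\smallskip
\emph{The subvariety.}
Let $W$ be the image under $\pi_0$ of the zero locus of~$F$.
It is defined over $\Q$ and contains~$t$.
Because $Y$ is irreducible over $\Q$ and $(b_{\alpha\beta})\neq0$, the form $F$ vanishes identically on no component of~$Y(\C)$.
On each component it is a modular form of weight $2rLk$ for the corresponding subgroup of~$\Gamma$.
The product of the norms of these forms is a non-zero modular form for $\Gamma$, of weight $2rL\Delta k$, with zero locus~$W$.
Thus $W\neq\Ag$ and $\deg W\leq2rL\Delta\deg\Ag\leq cQ^\kappa$.
\end{proof}

If (a) fails, then Lemmas \ref{concentration} and~\ref{auxiliary} give $R^\delta\leq c(h(\log Q)/\epsilon)^\kappa$.
Taking $\kappa$-th roots yields the required bound for~$\epsilon$.
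\qed

\subsection{End of proof of Theorems~\ref{main} and~\ref{generic}}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $Z=\min(N_P,D(t))$, and let $\eta>0$ be small in terms of~$g$.
We shall take $\delta\leq\eta$.
The theorem is then trivial if $P>Z^\eta$ or if $Z$ is bounded, so assume that $P\leq Z^\eta$ and that $Z$ is large.

By Proposition~\ref{clusters}, $t$ has a cluster of size at least $Z^\eta$ and level $Q\leq c_1Z^{2\eta\kappa_1}$.
By Proposition~\ref{zero}, every proper subvariety over $\Q$ which contains $t$ has degree at least $c^{-1}Z^{1/\kappa-\eta}$.
When $\eta$ is small and $Z$ is large, this excludes alternative (a) of Proposition~\ref{criterion}.
So (b) holds.
Since $h(t)\leq c(1+\log N)$ and $\log Q\leq c\log Z$, the theorem follows with a sufficiently small~$\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
Here $\delta$ is the exponent of Theorem~\ref{main}.
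Every point of the isogeny class is Hodge generic.
As $\Sp_{2g}$ is almost simple, the only weakly special subvariety of positive dimension through such a point is $\Ag$, so $D(t)=\infty$.
For (i), apply Theorem~\ref{main} with $P=\max(2,N^{\delta/2})$.
The density statement follows because $\mu$ has full support and only finitely many points have a given complexity.

For (ii), consider the integers $m\geq2$ such that $m_P\geq P^{2/\delta}$ for some $P\geq\max(2,\log m)$.
If $m(t)$ is one of them, the error in Theorem~\ref{main} is $O(\|f\|/\log m(t))$.
It remains to show that they have density one.

Fix $b\geq1$, and for large $x$ put $P_j=(\log x)^{2^j}$.
The sum of $1/p$ over the primes in $(P_{j-1},P_j]$ tends to $\log2$ as $x\to\infty$.
For a random integer $m\leq x$, count its prime factors in each of these intervals, $1\leq j\leq b$.
A computation of factorial moments shows that the counts converge to independent Poisson variables of mean $\log2$.
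If the $j$-th count is at least $4/\delta$, then $m_{P_j}\geq P_j^{2/\delta}$.
So the complement of our set has upper density at most $\lambda^b$, for some $\lambda<1$ independent of~$b$.
Now let $b\to\infty$.
\end{proof}

\section{Subvarieties containing a Galois orbit}\label{sec:zero}

In this section we deduce Proposition~\ref{zero} from Proposition~\ref{clusters}.
A subvariety defined over $K$ which contains $t$ also contains the points of every cluster at~$t$.
Either we can lower its dimension by intersecting it with a Hecke translate, or one of its components is preserved by many branches of a Hecke correspondence.
We deal with the second possibility first.

\subsection{Subvarieties with many self-correspondences}

\begin{lemma}\label{stabiliser}
There is a constant $c_4$, depending only on $g$, with the following property.
Let $W\subset\Ag$ be irreducible of positive dimension and let $\Wt$ be a component of $\pi^{-1}(W)$.
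Suppose that the elements $\gamma\in G(\Q)$ which preserve $\Wt$ give more than $c_4\deg W$ distinct maps $\pi\circ\gamma\colon\Wt\to W$.
Then every point of $W$ lies on a weakly special subvariety $V\subset W$ with $\dim V>0$ and $\deg V\leq c_4\deg W$.
\end{lemma}

\begin{proof}
In this proof constants depend only on~$g$.
Let $\Gamma_W$, $H$ and $X$ be as in section~\ref{subsec:monodromy}.

\smallskip
\emph{A lower bound for volumes.}
Let $\cS'$ be a subgroup of $H^\ad(\Q)\cap H^\ad(\R)^+$ which preserves both $\Wt$ and a lattice in $\Lie H$.
We claim that
\begin{equation}\label{lower}
\vol(\cS'\backslash\Wt)\geq c^{-1}.
\end{equation}
Let $\Gamma'$ be the group of all elements of $H^\ad(\Q)\cap H^\ad(\R)^+$ which preserve the lattice and act trivially on it modulo~$3$.
This is a neat arithmetic group, and $\cS'\cap\Gamma'$ has bounded index in~$\cS'$.
The image $W'$ of $\Wt$ in $\Gamma'\backslash X$ is an algebraic subvariety, because $\Gamma'$ is commensurable with the image of $\Gamma\cap H(\R)^+$.
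The canonical bundle of $\Gamma'\backslash X$ extends to an ample line bundle on the Baily--Borel compactification \cite[Proposition~3.4]{Mum}, so $W'$ has degree at least $1$ with respect to it.
Its Chern form is bounded by a constant times the K\"ahler form of $\Hg$, since $X$ is totally geodesic and so has bounded curvature.
Hence $\vol W'\geq c^{-1}$, which gives~\eqref{lower}.

\smallskip
\emph{The stabiliser.}
Suppose that $\gamma\in G(\Q)$ preserves~$\Wt$.
Then $\gamma\Gamma_W\gamma^{-1}$ is commensurable with $\Gamma_W$, so $\gamma$ normalises $H$ and preserves~$X$.
A point of $X$ is the only point of $X$ fixed by its stabiliser in $H(\R)^+$.
Hence the action of $\gamma$ on $X$ is determined by the automorphism of $H$ which it induces.

Let $\cS$ be the group of those automorphisms so obtained which lie in $H^\ad(\R)^+$, and let $\cS_0\subset\cS$ consist of those coming from~$\Gamma_W$.
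The group $H^\ad(\R)^+$ has bounded index in the automorphism group of~$H_\R$.
Therefore
\begin{equation}\label{index}
[\cS:\cS_0]\geq c^{-1}c_4\deg W,\qquad\vol(\cS_0\backslash\Wt)\leq c\deg W.
\end{equation}
Both groups are Zariski dense in~$H^\ad$.
They act faithfully on $X$, because they consist of rational points and $H$ has no $\Q$-factor which is compact over~$\R$.

Suppose that $\cS$ is discrete in the isometry group of~$X$.
The elements which fix $\Wt$ pointwise form a finite normal subgroup, which is trivial by Zariski density.
So $\cS$ acts freely outside a null subset of $\Wt$, and
\[ \vol(\cS_0\backslash\Wt)=[\cS:\cS_0]\vol(\cS\backslash\Wt). \]
In particular the index is finite.
Since $\cS_0$ preserves a lattice in $\Lie H$, so does~$\cS$.
Now \eqref{lower} and~\eqref{index} contradict each other if $c_4$ is large.

Thus the closure of $\cS$ in the isometry group of $X$ has positive dimension.
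It preserves $\Wt$, and its Lie algebra is normalised by $\cS_0$ and hence is an ideal.
So $\Wt$ is stable under a non-compact simple factor $H_0$ of $H(\R)^+$.
Let $H_1$ be the $\Q$-simple factor of $H$ containing~$H_0$.
The lattice $\Gamma\cap H_1(\R)^+$ is irreducible, so $\pi(H_0x)$ is dense in $V_x=\pi(H_1(\R)^+x)$ for every $x\in\Wt$.
Hence $W$ contains the weakly special subvarieties $V_x$, and these cover~$W$.

\smallskip
\emph{The degree of $V_x$.}
The connected group $H_1(\R)^+$ maps $\Wt$ into $\pi^{-1}(W)$, so it preserves~$\Wt$.
Writing $H^\ad=H_1^\ad\times H_2$ and $X=X_1\times X_2$, we get $\Wt=X_1\times\Wt_2$.
Let $\cS_1$ and $\cS_2$ be the kernel and the image of the projection $\cS_0\to H_2(\Q)$.
Each $V_x$ is an image of $\cS_1\backslash X_1$, so it suffices to bound the volume of this quotient.
If $H_2$ is trivial, this is done by~\eqref{index}.

Otherwise $\cS_2$ is Zariski dense in $H_2$ and preserves a lattice in $\Lie H_2$.
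Hence $\dim\Wt_2>0$ and, as above, $\cS_2$ acts freely outside a null subset of~$\Wt_2$.
Fubini's theorem gives
\[ \vol(\cS_0\backslash\Wt)=\vol(\cS_1\backslash X_1)\,\vol(\cS_2\backslash\Wt_2). \]
The image of $\Wt$ in a product of arithmetic quotients of $X_1$ and $X_2$ is algebraic, and so the image of $\Wt_2$ in the second factor is algebraic.
The proof of~\eqref{lower} therefore applies to $\cS_2$ and~$\Wt_2$.
We conclude that $\vol(\cS_1\backslash X_1)\leq c\deg W$, with $c$ independent of~$c_4$.
This proves the lemma when $c_4$ is large.
\end{proof}

\subsection{Proof of Proposition~\ref{zero}}

Let $W\neq\Ag$ be a subvariety containing $t$, defined and irreducible over $K$, of degree at most~$T$.
We shall show that either $\min(N_P,D(t))\leq c(PT)^\kappa$, or $t$ lies on a subvariety over $K$ of smaller dimension and of degree at most $c(PT)^\kappa$.
The proposition follows by applying this at most $n$ times.

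If $\dim W=0$, then $[K(t):K]\leq T$.
Adding a level $3$ structure gives a model of $A_t$ over an extension of $K(t)$ of bounded degree.
So $N\leq cT^\kappa$ by Theorem~\ref{isogeny}.

Suppose that $\dim W>0$.
By Proposition~\ref{clusters}, either $N_P\leq c(PT)^\kappa$, and we are done, or $t$ has a cluster of size $R>c_4T^2$ and level $Q\leq c(PT)^\kappa$.
In the latter case, a level structure on $A_t$ gives a point $y\in\Ag(3Q^2)$ above $t$ and morphisms $\pi_1,\dotsc,\pi_R$ as in section~\ref{subsec:hecke}, such that each $\pi_i(y)$ is a conjugate of~$t$.
Let $W'$ be a geometric irreducible component of $\pi_0^{-1}(W)$ through~$y$.
Each $\pi_i(W')$ is a geometric component of~$T_Q(W)$.

Assume first that some $\pi_i(W')$ is not contained in~$W$.
Let $W^\sharp$ be the union of the geometric components of $T_Q(W)$ which are not contained in~$W$.
Then $W\cap W^\sharp$ is defined over $K$ and has smaller dimension than~$W$.
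It contains $\pi_i(y)$, and hence~$t$.
Its degree is at most $Q^{8g^2}T^2$ by Lemma~\ref{hecke-degree} and B\'ezout's theorem, as required.

Assume now that every $\pi_i(W')$ is a geometric component of~$W$.
There are at most $T$ such components.
So one of them, say $W_1$, is equal to $\pi_i(W')$ for more than $c_4T$ indices~$i$.
We consider only these indices.
Note that $W_1$ has positive dimension and contains a conjugate of~$t$.

If two of the maps $\pi_i$ agree on $W'$, then $W_1\subset\Sigma_{Q^2}$.
Lemma~\ref{hecke-degree} then gives $D(t)\leq cQ^{16g^2}$.

Otherwise, let $\Wt'\subset\Hg$ be a component of the preimage of $W'$ and write $\pi_i=\pi\circ\gamma_i$.
The sets $\gamma_i\Wt'$ are components of $\pi^{-1}(W_1)$.
After multiplying each $\gamma_i$ on the left by an element of $\Gamma$, we may assume that they are all equal to one component~$\Wt$.
Fix an index~$i_0$.
The elements $\gamma_i\gamma_{i_0}^{-1}$ preserve $\Wt$ and give distinct maps $\Wt\to W_1$.
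By Lemma~\ref{stabiliser}, $D(t)\leq c_4T$.
\qed

\section{Clusters in an isogeny class}\label{sec:clusters}

It remains to prove Proposition~\ref{clusters}.
The idea is to let the Galois group move only a small part of the kernel of a minimal isogeny.
The isogeny theorem shows that this part has many conjugates.
When $N_P$ is a product of small prime powers, we move the kernel at a few of those primes.
When it contains a large prime power, we use a congruence subgroup at that prime, together with the following lemma.

\begin{lemma}\label{padic}
Let $T$ and $\Lambda$ be lattices in $\Q_p^{2g}$, and let $u\in1+p^2\End T$.
If $u^{p^i}\Lambda=\Lambda$, then $p^{2g(i+2)}u\Lambda\subset\Lambda$.
\end{lemma}

\begin{proof}
Write $u^{p^i}=1+p^{i+2}z$.
Then $z\in\End T$ and $p^{i+2}z\in\End\Lambda$.
Using the $p$-adic logarithm and exponential, we have
\[ u=\sum_{j\geq0}\binom{p^{-i}}{j}p^{(i+2)j}z^j. \]
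The coefficient of $z^j$ lies in $(p^{2j}/j!)\Z_p$, so the coefficients are integral and tend to zero.
By the Cayley--Hamilton theorem, $u$ is therefore a $\Z_p$-linear combination of $1,z,\dotsc,z^{2g-1}$.
Each of these, multiplied by $p^{2g(i+2)}$, maps $\Lambda$ into itself.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{clusters}]
Let $\phi\colon A\to A_t$ be an isogeny of degree $N$, with kernel~$C$.
Use $\phi$ to regard $\Lambda=H_1(A_t,\Z)$ as a lattice in $H_1(A,\Q)$, so that $C=\Lambda/H_1(A,\Z)$.
Let $U=\prod_pU_p$ be the image of $\Gal(\Qbar/K)$ in $\prod_p\GL(T_pA)$.
It acts on the set of lattices in $H_1(A,\Q)$.

The pull-back under $\phi$ of the polarisation of $A_t$ is the polarisation of $A$ composed with an endomorphism, so it is defined over~$K$.
It follows that if $u\in U$ is the image of $\sigma$, then $u\Lambda$ is self-dual for the symplectic form of $A_t$ and defines the point~$\sigma(t)$.
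So we have to find $R$ lattices in the orbit $U\Lambda$ which are $Q$-neighbours of $\Lambda$, for a suitably small~$Q$.

Let $M$ be a divisor of $N$ which is prime to $N/M$, and let $C_M$ be the subgroup of $C$ of order~$M$.
No isogeny $A\to A/C_M$ has degree less than $M$, since otherwise its composite with $A/C_M\to A/C$ would have degree less than~$N$.
The variety $A/C_M$ is defined over an extension of $K$ whose degree is the size of the orbit~$UC_M$.
By Theorem~\ref{isogeny},
\[ M\leq c_5\,|UC_M|^{\kappa_2} \]
for constants $c_5\geq1$ and $\kappa_2\geq1$.
Put $x=c_5(RP^{8g^2})^{\kappa_2}$.
Thus $M\geq x$ implies $|UC_M|\geq RP^{8g^2}$.
By taking $c_1$ and $\kappa_1$ large, we may assume that $N_P\geq x$.

Suppose first that every prime power dividing $N_P$ is less than~$x$.
Multiplying together the maximal ones in turn, we find $M$ as above with $x\leq M<x^2$.
The subgroup $\prod_{p\mid M}U_p$ of $U$ moves $C_M$ to at least $R$ subgroups, all killed by $M$, and it fixes the rest of~$C$.
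The resulting lattices are $M$-neighbours of~$\Lambda$.
They form a cluster of size at least $R$ and level less than~$x^2$.

Suppose instead that, for some prime $p\leq P$, the largest power of $p$ dividing $N$ is at least~$x$.
Then $|U_p\Lambda|\geq Rp^{8g^2}$.
Put $U_{p,j}=U_p\cap(1+p^j\End T_pA)$.
The index of $U_{p,2}$ in $U_p$ is at most $p^{8g^2}$, so $|U_{p,2}\Lambda|\geq R$.
For large $j$, the group $U_{p,j}$ fixes~$\Lambda$.
Let $j\geq2$ be maximal such that $|U_{p,j}\Lambda|\geq R$.
Since $U_{p,j}$ is a pro-$p$ group and $[U_{p,j}:U_{p,j+1}]\leq p^{4g^2}$, we have
\[ R\leq|U_{p,j}\Lambda|=p^i<Rp^{4g^2} \]
for some~$i$.

An element $u\in U_{p,j}$ permutes this orbit in cycles whose lengths are powers of~$p$.
Hence $u^{p^i}\Lambda=\Lambda$.
Applying Lemma~\ref{padic} to $u$ and to $u^{-1}$, we see that $u\Lambda$ is a $Q$-neighbour of $\Lambda$, where
\[ Q=p^{2g(i+2)}\leq\bigl(RP^{4g^2+2}\bigr)^{2g}. \]
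So $U_{p,j}\Lambda$ is a cluster of the required size and level.
\end{proof}

\end{document}
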